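# Long-range loop-erased random walk converges in the natural parametrization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the loop erasure of a symmetric random walk on $\mathbb Z^d$ whose step distribution is asymptotic to a multiple of $|x|^{-d-\alpha}$, where $d/2<\alpha<\min(d,2)$. Run at constant speed and rescaled, it converges in the Skorokhod $J_1$ topology to an isotropic self-similar process depending only on $d$ and $\alpha$. Its mean length in a ball is regularly varying with an index $\beta\in[d-\alpha,\alpha)$, and we find the asymptotics of its one-point function. The proofs rest on estimates of harmonic functions which are uniform in the set where the walk is killed.

## 1. Introduction and statement of results

This paper determines the scaling limit of a loop-erased Lévy flight below the upper critical dimension, together with its time parametrization. The tools come from probabilistic potential theory.

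Fix $d\in\{1,2,3\}$ and $d/2<\alpha<\min(d,2)$. Let $p$ be a symmetric, strictly positive probability distribution on $\mathbb Z^d\setminus\{0\}$ such that $|x|^{d+\alpha}p(x)\to A_p\in(0,\infty)$ as $|x|\to\infty$. The random walk $S$ from $0$ with steps $p$ is transient. Erasing its loops chronologically gives an infinite self-avoiding path $\gamma=\mathrm{LE}(S)=(\gamma_0,\gamma_1,\dots)$. Since $\alpha>d/2$, loops are erased on every scale.

Loop-erased random walk was introduced by Lawler [L]. For the simple random walk, the scaling limit was obtained in [LSW] for $d=2$ and by Kozma [K] for $d=3$. Convergence in the *natural parametrization*, in which every step takes the same time, is a separate problem. It was solved in [LV] for $d=2$ and in [LS] for $d=3$; see also [Sh] for the growth exponent and [HLS] for the one-point function. Universality of the unparametrized limit in $d=3$ was recently proved in [CCLS], under a bound on the jumps that excludes our walks. Cao [C] constructed scaling limits on resistance spaces, where points are not polar.

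The work closest to ours is that of Xiao, Pan, Fan and Deng [X]. Their simulations of the long-range model indicate a growth exponent which equals $\alpha$ for $\alpha<d/2$ and is smaller for $\alpha>d/2$. We know of no rigorous result in the literature on the length of $\gamma$ in our range of $\alpha$.

Our argument uses several earlier ideas.

- Lemma 1 is a lattice form of the uniform boundary Harnack estimate, which goes back to [SW] and [BKK]. We use it in the form given by Kaleta and Kulczycki [KK, Section 3]: a harmonic function is bounded by a mean lifetime times a weighted integral, with a constant independent of the killing. See [CC] for general jump kernels.
- Comparing two lattices by changing one cube at a time is Kozma's method [K]. We combine it with Cao's partial loop erasure [C] and an intersection argument of Lyons, Peres and Schramm [LPS].
- Approximating the length by a count of mesoscopic features, through a coupling of two-sided paths, is the strategy of [LV] and [LS]. Here the features are jumps, and Lemma 1 takes the place of the separation lemmas.

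To state the results, put $\mathsf n(N)=\mathbf E\,\#\{k:|\gamma_k|<N\}$.

**Theorem 1.** *There is $\beta=\beta(d,\alpha)\in[d-\alpha,\alpha)$ such that $\mathsf n$ is regularly varying with index $\beta$. As $N\to\infty$, the processes*
$$N^{-1}\gamma_{\lfloor \mathsf n(N)t\rfloor},\qquad t\ge0,$$
*converge in law in the $J_1$ topology to a process $\Gamma$. The law of $\Gamma$ depends only on $d$ and $\alpha$ and is invariant under orthogonal maps. For every $\lambda>0$, the processes $(\Gamma_{\lambda^\beta t})$ and $(\lambda\Gamma_t)$ have the same law.*

Since $\beta<\alpha$, the limit is not the $\alpha$-stable process. The next theorem gives the probability of visiting a point.

**Theorem 2.** *Let $\sigma_d$ be the area of the unit sphere, with $\sigma_1=2$. Then*
$$\mathbf P(z\in\gamma)\sim\frac{\beta}{\sigma_d}\,\frac{\mathsf n(|z|)}{|z|^d},\qquad |z|\to\infty .$$

**Corollary 1.** *Let $M_N=\min\{k:|\gamma_k|\ge N\}$, and let $T$ be the exit time of $\Gamma$ from the unit ball. Then $0<T<\infty$ almost surely, $M_N/\mathsf n(N)\to T$ in law, and $\mathbf EM_N\sim\mathsf n(N)\,\mathbf ET$. In particular $\mathbf EM_N=N^{\beta+o(1)}$.*

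We do not compute $\beta$, and we do not claim that $\mathsf n(N)N^{-\beta}$ converges. The recurrent case $d=1\le\alpha$ is not treated.

The first step towards Theorem 1 concerns the large jumps. Let $w$ be continuous with compact support in $\{(x,y)\in\mathbb R^d\times\mathbb R^d:x\ne y\}$, and let $f$ be bounded and uniformly continuous on $\mathbb R\times\mathbb R^d$. For a path $\eta$ put
$$\Psi_{f,w}(\eta)=\sum_kf(t_k,\eta_k)\,w(\eta_k,\eta_{k+1}),\qquad t_k=\sum_{j<k}w(\eta_j,\eta_{j+1}).$$

**Theorem 3.** *Let $O$ be an orthogonal map. For any finitely many pairs $(f,w)$, the variables $\Psi_{f,w}(\delta O\gamma)$ have bounded moments and converge jointly in law as $\delta\to0$. The limit depends neither on $p$ nor on $O$.*

Section 2 fixes notation and recalls known facts. Section 3 contains the uniform estimates, and Section 4 uses them to show that $\gamma$ is easily hit by an independent walk. Theorem 3 is proved in Section 5. Section 6 studies $\gamma$ near one of its points, and Section 7 completes the proofs.

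## 2. Preliminaries

Constants $c,C$, and those implied by $\lesssim$ and $\asymp$, depend only on $d,\alpha,p$ and the constant $\Lambda$ below, unless indicated otherwise. We write $\tau_U$ for exit times and $T_U$ for hitting times. Balls are open, and we identify a set with the vertices it contains.

A *network* is a locally finite set $V\subset\mathbb R^d$ containing $0$, with masses $\mu(x)$ bounded away from $0$ and $\infty$, and with symmetric conductances $J(x,y)$, $x\neq y$. Put $\ell(x)=\mu(x)^{1/d}$ and $\delta=\sup\ell$. We require:

- **(N1)** $|x-y|\ge(\ell(x)+\ell(y))/\Lambda$ for $x\ne y$.
- **(N2)** $\mu(B(x,R))\ge R^d/\Lambda$ if $x\in V$ and $R>0$, and also if $x\in\mathbb R^d$ and $R\ge\Lambda\delta$.
- **(N3)** $\Lambda^{-1}\le J(x,y)|x-y|^{d+\alpha}/(\mu(x)\mu(y))\le\Lambda$.

By (N1), $\mu(B(x,R)\setminus\{x\})\lesssim R^d$ for $x\in V$. A *lattice* is the network $V=\delta O\mathbb Z^d$ with $\mu=\delta^d$ and $J(x,y)=\delta^{d-\alpha}p(O^{-1}(y-x)/\delta)/A_p$.

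The walk $X$ jumps from $x$ to $y$ at rate $J(x,y)/\mu(x)$. Its jump chain has transition probabilities $P(x,y)$, and its mean holding time at $x$ is $\mathsf t(x)$. In any network, $\gamma$ denotes the loop erasure of $X$ started at $0$.

We use the following result of Chen and Kumagai [CK, Theorems 1.1 and 4.14]. Let a closed subset of Euclidean space carry a measure giving mass $\asymp R^d$ to each ball of radius $R$ centred in the set. Then the symmetric jump process with kernel $\asymp|a-b|^{-d-\alpha}$ has a transition density $\asymp\min(t^{-d/\alpha},t|a-b|^{-d-\alpha})$, and its bounded harmonic functions are Hölder continuous. The constants depend only on the comparison constants. The bounds are stated there for $t\le1$ and extend to all $t$ by scaling.

To apply this, replace each $x\in V$ by the closed ball of radius $\ell(x)/(4\Lambda)$ with uniformly spread mass $\mu(x)$. Use the kernel $J(x,y)/(\mu(x)\mu(y))$ between different balls and $|a-b|^{-d-\alpha}$ within a ball. The resulting process projects onto $X$. Hence the density of $X$ with respect to $\mu$ satisfies
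$$q_t(x,y)\lesssim\min\big(t^{-d/\alpha},\,t|x-y|^{-d-\alpha}\big),\tag{1}$$
and bounded harmonic functions are Hölder continuous in the interior, uniformly in the network. The Green function therefore satisfies $G(x,y)\lesssim(\ell(x)+|x-y|)^{\alpha-d}$. Further standard consequences are
$$\mathbf P^x(\tau_{B(x,R)}\le t)\lesssim tR^{-\alpha}\qquad(R>0),\tag{2}$$
$$\mathbf E^x\!\int_0^\infty\!\mathbf 1_{B(z,R)}(X_t)\,dt\lesssim R^\alpha,\qquad\mathbf P^x(T_{B(z,R)}<\infty)\lesssim\Big(\frac R{R+|x-z|}\Big)^{d-\alpha}\qquad(R\ge\delta).\tag{3}$$

Next we recall the loop description of loop erasure; see [LL] and [LJ]. The weight $P(\omega)$ of a finite walk is the product of its transition probabilities. The loop measure
$$\mathfrak m=\int_0^\infty\frac{dt}t\sum_x\mathbf P^x(X[0,t]\in\cdot\,,\ X_t=x)$$
is restricted to loops with at least one jump, and is invariant under rotation of time. For finite $E\subset U\subset V$ put $F_U(E)=\exp\mathfrak m(\text{loops in }U\text{ meeting }E)$. Then $F_U(\{x\})$ is the total weight of walks from $x$ to $x$ in $U$, and
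$$F_U(E\cup E')=F_U(E)F_{U\setminus E}(E')\qquad\text{for disjoint }E,E'.$$

The walks in $U$ with loop erasure $\eta$ have total weight $W_U(\eta)=P(\eta)F_U(\eta)$. We write $W=W_V$. Let $\mathsf L_U^x$ be the law of $\mathrm{LE}(X)$ under $\mathbf P^x$, restricted to the event that $X$ never leaves $U$. If $\eta$ goes from $o$ to $x$ and $\zeta$ starts at $v$, then
$$\mathsf L_U^o(\eta\oplus d\zeta)=W_U(\eta)\,P(x,v)\,\mathsf L^v_{U\setminus\eta}(d\zeta).\tag{4}$$
For finite $E$,
$$\mathsf L^v_{U\setminus E}(d\zeta)=\mathbf 1_{\{\zeta\cap E=\emptyset\}}\,e^{-\mathfrak m(\text{loops in }U\text{ meeting }E\text{ and }\zeta)}\,\mathsf L_U^v(d\zeta),\tag{5}$$
and the same formula holds for $W$.

We also use a deterministic *stability property*. Let $R_1<R_2$. Suppose that a walk has left $B(0,R_2)$ by time $\tau$ and avoids it afterwards, and that it avoids $B(0,R_1)$ after first leaving $B(0,R_2)$. Then its loop erasure agrees with that of its part up to time $\tau$ as far as the first vertex outside $B(0,R_2)$, and has no later vertex in $B(0,R_1)$.

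## 3. Uniform estimates of harmonic functions

In this section $z\in\mathbb R^d$ is fixed, $B(\rho)=B(z,\rho)$ and $\rho\ge\delta$. The set $U\subset V$ is arbitrary, and no constant depends on it. Put
$$\|h\|_\rho=\sum_y\mu(y)|h(y)|\,(\rho+|y-z|)^{-d-\alpha}.$$

**Lemma 1.** *Let $h\ge0$ be bounded, zero off $U$ and harmonic in $U\cap B(4\rho)$. Put $s(x)=\mathbf E^x\tau_{U\cap B(4\rho)}$. Then*
$$h(x)\lesssim s(x)\|h\|_\rho\lesssim\rho^\alpha\|h\|_\rho,\qquad x\in B(2\rho).$$

*Proof.* Scale so that $\rho=1$ and $\|h\|_1=1$. The function $h$ is subharmonic in $B(4)$. For $x\in B(7/2)$ let $r(x)$ be a quarter of the distance from $x$ to $\partial B(7/2)$. Stop $X$ at $\tau_{B(x,r(x))}\wedge\varepsilon r(x)^\alpha$. By (1), (2) and (N3),
$$h(x)\le C\varepsilon\sup_{B(x,2r(x))}h+C_\varepsilon\, r(x)^{-d}.$$
Take $\varepsilon$ small and choose $x$ maximizing $r(x)^dh(x)$. This gives $h\le C$ on $B(3)$.

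Put $v=(h-Ms)_+$ and $\phi=v^{1/(2\alpha)}$. Then $\phi\le C_1$ on $B(3)$, with $C_1$ independent of $M$. Suppose $v(x_0)>0$ for some $x_0\in B(2)$. We show that $M\le C$.

Let $x$ maximize $\phi(y)-2C_1|y-x_0|$ over the vertices $y\in B(3)$. Then $\phi(x)>0$, $|x-x_0|\le1/2$, and $\phi(y)\le\phi(x)+2C_1|y-x|$ on $B(3)$. With $R=\phi(x)/(20C_1)$ it follows that
$$v\le\tfrac32v(x)\ \text{ on }B(x,R),\qquad v(y)\lesssim|y-x|^{2\alpha}\ \text{ on }B(3)\setminus B(x,R).$$

Let $\sigma$ be the exit time from $\{v>0\}\cap B(x,R/2)$. On this set the generator applied to $h-Ms$ equals $M$. Hence $v(x)+M\mathbf E^x\sigma\le\mathbf E^xv(X_\sigma)$.

Jumps landing outside $B(x,R)$ contribute at most $C\mathbf E^x\sigma$ to the right side, because $\sum_{y\in B(3)\setminus\{x\}}\mu(y)|y-x|^{\alpha-d}\lesssim1$ and $\|h\|_1=1$. Any other contribution requires $\sigma=\tau_{B(x,R/2)}$. By (2) and Markov's inequality, this event has probability at most $\frac12+CR^{-\alpha}\mathbf E^x\sigma$. Therefore
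$$v(x)+M\mathbf E^x\sigma\le\tfrac34v(x)+C\big(v(x)R^{-\alpha}+1\big)\mathbf E^x\sigma .$$
Since $v(x)R^{-\alpha}\lesssim\phi(x)^\alpha\lesssim1$, we get $M\le C$. The last inequality of the lemma is (3). ∎

We consider two kinds of *terminal walks in $U$*. The first are infinite walks staying in $U$, with their probability. The second are finite walks in $U$ ending at a fixed vertex $o$, with weight $P(\omega)$. In either case $h_U(v)$ denotes the total mass of terminal walks from $v$. Conditions on $o$ concern the second kind only.

**Lemma 2.** *If $\rho\le R$ and $|o-z|\ge4R$, then*
$$\|h_U-h_{U\setminus B(\rho)}\|_R\lesssim(\rho/R)^{d-\alpha}\|h_U\|_R.$$
*Consequently there is $K\ge4$ such that $\|h_U\|_\rho\lesssim\|h_{U\setminus B(\rho)}\|_\rho$ whenever $|o-z|\ge K\rho$.*

*Proof.* At $v$ the difference is at most $\mathbf P^v(T_{B(\rho)}<\infty)\sup_{B(\rho)}h_U$. Apply (3), and Lemma 1 at scale $R$, and sum over $v$. For the second assertion take $R$ to be a large multiple of $\rho$. ∎

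For a fixed $\kappa\in(0,1)$, chosen in Lemma 4, put $B^*=B^*(z,\rho)=B(z+6\rho e_1,\kappa\rho)$. On self-avoiding paths $\xi$ in $B^*$ define the measure
$$\mathsf P(\xi)=\sum_{u\in B^*}\mu(u)\int_0^\infty\mathbf P^u\big(t<\tau_{B^*},\ \mathrm{LE}(X[0,t])=\xi\big)\,dt .$$

**Lemma 3.** *Let $x\in B(\rho)$, $L\ge8$ and $|o-z|\ge KL\rho$. Sample, proportionally to its weight, a walk from $x$ whose first step leaves $B(\rho)$ and which is terminal in $U$ from then on.*

*(a) With probability at least $c_L$, the walk stays in $B(4\rho)$ until it jumps out of $B(L\rho)$, and never returns to $B(L\rho)$.*

*(b) Let $B^*\subset U$, and let $\mathcal P$ be a family of self-avoiding paths in $B^*$. With probability at least $c\rho^{-d-\alpha}\mathsf P(\mathcal P)$, the walk stays in $B(4\rho)$, jumps into $B^*$, performs there a walk with loop erasure in $\mathcal P$, and then leaves $B(8\rho)$ for good in one jump.*

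*(c) For infinite walks with $U=V$, the walk first leaves $B(4\rho)$ at a given $u\in B^*$ with probability at least $c\mu(u)\rho^{-d}$.*

*Proof.* Put $\mathfrak s=\mathsf t(x)+\sum_{v\in B(2\rho)\setminus B(\rho)}P(x,v)s(v)$. By Lemma 1 and (N3), the total weight $\sum_{v\notin B(\rho)}P(x,v)h_U(v)$ is $\lesssim\mathfrak s\|h_U\|_\rho$.

Let $y\notin B(5\rho)$. Consider the walks that go from $x$ to $y$ either directly, or by stepping into $B(2\rho)\setminus B(\rho)$, staying in $U\cap B(4\rho)$, and then jumping to $y$. By (N3), their total weight is $\asymp\mathfrak s\,\mu(y)|y-z|^{-d-\alpha}$. Since $\|1\|_\rho\lesssim\rho^{-\alpha}$, this proves (c).

It also shows that the events in (a) and (b) have weights at least
$$c\,\mathfrak s\,\|h_{U\setminus B(L\rho)}\|_{L\rho}\qquad\text{and}\qquad c\,\mathfrak s\,\rho^{-d-\alpha}\,\mathsf P(\mathcal P)\,\|h_{U\setminus B(8\rho)}\|_{8\rho}.$$
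Lemma 2 completes the proof. ∎

## 4. Hitting the loop-erased walk

In this section $\rho_k=8^k\rho_0$ for $1\le k\le n$, and $\kappa\rho_0\ge2\Lambda\delta$.

**Lemma 4.** *There is $\kappa\in(0,1)$ with the following property. If $R\ge\rho_0$ and $n\ge4$, then with probability at least $1-C(R/\rho_0)^d8^{-3dn}$, for every $z\in B(0,R)$ the walk misses at least $n/2$ of the balls $B^*(z,\rho_k)$.*

*Proof.* It suffices to treat the points $z$ of a $\kappa\rho_0$-net, with the radii of the balls doubled. By (3), the probability of going from the $i$-th ball to the $k$-th is at most $C\kappa^{d-\alpha}8^{-(d-\alpha)(i-k)_+}$. For any sequence $k_1,\dots,k_m$ in $[1,n]$,
$$\sum_j(k_{j-1}-k_j)_+\ge\tfrac12\sum_j|k_j-k_{j-1}|-\tfrac n2.$$
So the probability of visiting $m=\lceil n/2\rceil$ of the balls is at most $n8^{(d-\alpha)n/2}(C\kappa^{d-\alpha})^{m-1}$. For small $\kappa$ this is at most $8^{-3dn}$. ∎

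**Lemma 5.** *Let $\sigma$ be a stopping time of $\gamma$, and let $z=\gamma_\sigma$. Call $k$ free if $B^*(z,\rho_k)$ misses $\gamma[0,\sigma]$. Let $\mathcal P_k$ be families of paths in these balls with $\mathsf P(\mathcal P_k)\ge c_0\rho_k^{d+\alpha}$. Call $k$ successful if $\gamma$ runs through a path of $\mathcal P_k$ after time $\sigma$ and before next leaving $B(z,\rho_{k+1})$.*

*Given $\gamma[0,\sigma]$, the number of successful $k$ dominates a binomial variable with one trial for each free $k$ and success probability $cc_0$.*

*Proof.* Let $\eta^k$ be the initial part of $\gamma$ that ends just *before* its first exit from $B(z,\rho_k)$ after $\sigma$. By (4), given $\eta^k$, the rest of $\gamma$ is the loop erasure of the walk in Lemma 3, with $U=V\setminus\eta^k$.

If $k$ is free, then $B^*(z,\rho_k)\subset U$. On the event in Lemma 3(b), the parts of the walk before, inside and after $B^*(z,\rho_k)$ are disjoint, so $k$ is successful. Success at $k$ is determined by $\eta^{k+1}$, and the lemma follows. ∎

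Let $\nu$ be the normalized restriction of $\mu$ to the ball concentric with $B^*$ of half its radius. Call a path $\xi$ in $B^*$ *thick* if $\mathbf P^\nu(T_\xi<\tau_{B^*})\ge c_0$. The next proof follows [LPS], and it is the only place where $\alpha>d/2$ is used.

**Lemma 6.** *If $c_0$ is small and $\kappa\rho\ge2\Lambda\delta$, the thick paths have $\mathsf P$-measure at least $c_0\rho^{d+\alpha}$.*

*Proof.* Let $X,Y$ be independent walks started from $\nu$. Kill each on leaving $B^*$ or at its own exponential time of mean $\rho^\alpha$, whichever comes first. Say that a walk *ends well* in the second case.

When $X_s=Y_t$, let $i$ and $j$ be the least indices of vertices of $\mathrm{LE}(X[0,s])$ visited by $X$ from time $s$ on and by $Y$ from time $t$ on, respectively. If $j\le i$, the $j$-th vertex belongs to both $\mathrm{LE}(X)$ and $Y$. Put
$$I=\iint\mu(X_s)^{-1}\,\mathbf 1\{X_s=Y_t,\ j\le i,\ \text{both walks end well}\}\,ds\,dt .$$
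Let $u\lesssim\rho^{\alpha-d}$ be the occupation density of the killed walk, and let $k(x)$ be the probability of ending well from $x$. The two futures are exchangeable, so by the Cauchy–Schwarz inequality and (2),
$$\mathbf EI\ge\tfrac12\sum_x\mu(x)u(x)^2k(x)^2\gtrsim\rho^{-d}\Big(\sum_x\mu(x)u(x)k(x)\Big)^2\gtrsim\rho^{2\alpha-d}.$$
Here the last sum is the mean lifetime on the event of ending well. Since $2\alpha>d$,
$$\mathbf EI^2\lesssim\rho^{2(\alpha-d)}\sum_{x,y\in B^*}\mu(x)\mu(y)G(x,y)^2\lesssim\rho^{4\alpha-2d}.$$
Thus $\mathbf P(I>0)\ge c$. For small $c_0$, it follows that $X$ ends well with a thick loop erasure with probability at least $c/2$. Finally, $\mathbf P(X\text{ ends well},\ \mathrm{LE}(X)=\xi)\lesssim\rho^{-d-\alpha}\mathsf P(\xi)$. ∎

Call $z\in\gamma$ *$r$-good* if, from every vertex of $B(z,r)$, an independent walk hits $\gamma\setminus B(z,r)$ before leaving $B(z,\sqrt r)$ with probability at least $1-r^{c_1}$. Here $c_1>0$ is a small constant.

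**Lemma 7.** *Let $R\ge1$, let $r$ be small, and let $\delta\le cr$. For every fixed $E\subset B(0,R)$, the probability that $\gamma$ meets $E$ and its first point in $E$ is not $r$-good is at most $C_Rr^c$.*

*Proof.* Let $z$ be that first point. Take $\rho_0=r$ and the largest $n$ with $\rho_{n+1}\le\sqrt r$. By Lemmas 4, 5 and 6, outside an event of probability $C_Rr^c$, the path $\gamma$ contains a thick path in $B^*(z,\rho_k)$ for at least $cn$ values of $k$.

Fix such a $\gamma$ and such a $k$. Condition the independent walk on its path just before its first exit from $B(z,\rho_k)$. By Lemma 3(c), it then hits the thick path before leaving $B(z,\rho_{k+1})$ with probability at least $c$. So it misses all these paths with probability at most $(1-c)^{cn}\le r^{c_1}$. ∎

**Lemma 8.** *Fix $R\ge1$ and $\varepsilon>0$, and let $r,\delta$ be as in Lemma 7. Consider the loops of diameter at least $\varepsilon$ whose intersection with $\gamma$ is a nonempty subset of $B(0,R)$ of diameter less than $r$. Their expected $\mathfrak m$-measure is at most $C_{R,\varepsilon}r^c$.*

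*Proof.* Such a loop, rooted at $x$, leaves $B(x,\varepsilon/2)$ and visits $B(0,R)$. By (1) and the strong Markov property, the loops of duration $t$ rooted at $x$ have mass at most $C_{R,\varepsilon}\mu(x)t(1+|x|)^{-d-\alpha}$. So durations below $t_0<1$ contribute at most $C_{R,\varepsilon}t_0$.

Let $t\ge t_0$. For at least a quarter of its rotations, the loop meets $\gamma$ during $[0,t/4]$. For a walk $Y$ independent of $\gamma$, let $H$ be the event that $Y[0,t/4]$ meets $\gamma$ and that $Y[0,t/2]\cap\gamma$ is a subset of $B(0,R)$ of diameter less than $r$.

Apply Lemma 7, given $Y$, to $E=Y[0,t/4]\cap B(0,R)$. Apart from the exceptional event of that lemma, on $H$ the walk $Y$ visits an $r$-good point of $B(0,R)$ by time $t/4$. The Markov property at the first such visit, and (3), give
$$\mathbf P^x(H)\le C_Rr^c(1+t^{-1})\,\mathbf P^x(T_{B(0,R)}\le t).$$
Since $\mu$ is invariant, (2) yields $\sum_x\mu(x)\mathbf P^x(T_{B(0,R)}\le t)\le C_R(1+t)$. Also $\mathbf P^x(H,\,Y_t=x)\lesssim\mu(x)t^{-d/\alpha}\mathbf P^x(H)$.

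As $d>\alpha$, durations above $t_0$ contribute at most $C_Rr^ct_0^{-1-d/\alpha}$. Take $t_0$ to be a small power of $r$. ∎

## 5. Convergence of the jumps

Given a grid of cubic cells, the *itinerary* of a path is the sequence of cells it visits, with consecutive repetitions deleted. Let $A$ be a ball inside a cell $D$. Let $X^A$ be the sequence of vertices visited by $X$, with each maximal run in $A$ replaced by one symbol $*$. Let $m_A(\gamma)$ be the $\mathfrak m$-measure of loops which leave $D$ and whose intersection with $\gamma$ is a nonempty subset of $A$.

**Lemma 9.** *There is a function of $X^A$, the same for all networks, whose law is within total variation distance $\mathbf Em_A(\gamma)$ of the law of the itinerary of $\gamma$.*

*Proof.* Let $\pi(X)$ be obtained by erasing chronologically only the loops based at vertices outside $A$, as in [C]. Its itinerary is a function of $X^A$. We may kill $X$ on leaving a finite set $U$ and afterwards let $U\uparrow V$. Indeed, both erasures stabilize by transience, and the loops meeting $A$ have finite measure.

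By the last-exit decomposition, the walks in $U$ that $\pi$ maps to $\omega$ have total weight $P(\omega)F_U(\omega\setminus A)$.

We first prove an identity. Let $U'$ be finite and let $a_1,\dots,a_k\in A\cap U'$ be distinct. Consider tuples of loops $l_i$ at $a_i$ in $U'\setminus\{a_1,\dots,a_{i-1}\}$ such that no vertex outside $A$ is visited twice by the tuple. Let $E$ be the set of vertices outside $A$ that the tuple visits. Then
$$\sum_{l_1,\dots,l_k}F_{U'}(E)\prod_iP(l_i)=F_{U'}(\{a_1,\dots,a_k\}).\tag{6}$$
To see this, fix $l_2,\dots,l_k$, and let $E'$ be the set of their vertices outside $A$. By the preceding paragraph, summation over $l_1$ turns $P(l_1)F_{U'}(E)$ into
$$F_{U'}(E')F_{U'\setminus E'}(\{a_1\})=F_{U'}(\{a_1\})F_{U'\setminus\{a_1\}}(E').$$
Induction on $k$ gives (6).

Now let $\eta$ be a possible value of $\gamma$. Let $a_1,\dots,a_k$ be its vertices in $A$, in order, and put $U'=(U\cap D)\setminus(\eta\setminus A)$. Insert in $\eta$ a tuple of loops as above. The resulting walks are distinct possible values of $\pi(X)$, with loop erasure $\eta$ and the same itinerary as $\eta$. By (6) and monotonicity of $F$ in the domain, their total probability is at least
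$$P(\eta)F_U(\eta\setminus A)F_{U'}(\eta\cap A)=\mathbf P(\gamma=\eta)\,e^{-m_A(\eta)}.$$
Summing over $\eta$ proves the lemma. ∎

Take two lattices $V^0,V^1$ with meshes $\delta_0,\delta_1$, and possibly different $p$ and $O$. Tile $\mathbb R^d$ by cubes $Q$ of diameter $r/10$, one of them centred at $0$. Given labels $\omega(Q)\in\{0,1\}$, form a *hybrid* as follows. In each cube $Q$ keep the vertices of $V^{\omega(Q)}$, with their masses, except those within $\delta_{\omega(Q)}$ of a cube with the other label. Vertices of the same lattice keep their conductance. Other pairs get $\mu(x)\mu(y)|x-y|^{-d-\alpha}$.

For $\delta_0,\delta_1\le cr$, hybrids are networks with a common $\Lambda$. Indeed, (N1) and (N3) are immediate. For (N2), a ball of radius $R\le r$ centred in $Q$ contains a ball of radius $cR$ at distance $cR$ from $\partial Q$; for larger $R$, add over cubes.

As $\delta_0,\delta_1\to0$, the measure $\mu$ converges vaguely to Lebesgue measure. Also $J(x,y)|x-y|^{d+\alpha}/(\mu(x)\mu(y))\to1$, uniformly when $|x-y|$ is bounded below.

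Let $B_0$, $B_1$ and $A_Q$ be the balls concentric with $Q$ of radii $r/10$, $r/5$ and $3r/10$.

**Lemma 10.** *Fix $r$ and two labellings that differ only at $Q$, and put $A=A_Q$. The total variation distance between the laws of $X^A$ in the two hybrids tends to $0$ as $\delta_0,\delta_1\to0$.*

*Proof.* The two networks agree outside $B_0$. We first compare exit distributions. Take common data with values in $[0,1]$ on the vertices outside $A$, possibly depending on the meshes. Let $u_\delta,u'_\delta$ be their harmonic extensions to $A$ in the two networks.

Along a subsequence, $u_\delta\mu\to u\,dx$ vaguely and, by Hölder continuity, $u_\delta\to u$ locally uniformly in $A$. The same holds for $u_\delta'$ with a limit $u'$, and $u=u'$ almost everywhere outside $A$.

Let $\phi\in C_c^\infty(A)$, and let $\chi\in C_c^\infty(A)$ equal $1$ near the support of $\phi$. Write $\mathcal E(u,v)=\sum_{x,y}J(x,y)(u(x)-u(y))(v(x)-v(y))$. By harmonicity,
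$$\mathcal E(u_\delta\chi,u_\delta\chi)=\sum_{x,y}J(x,y)u_\delta(x)u_\delta(y)(\chi(x)-\chi(y))^2\le C_\chi .$$
So in the equation $\mathcal E(u_\delta,\phi)=0$, pairs at distance less than $\epsilon$ contribute $O(\epsilon^{1-\alpha/2})$. The remaining sum converges to the corresponding integral. Letting $\epsilon\to0$ gives $\int u\,(-\Delta)^{\alpha/2}\phi=0$, and likewise for $u'$.

Thus $u-u'$ is bounded, vanishes outside the ball $A$, and is $\alpha$-harmonic in $A$ by Weyl's lemma [BB]. The Poisson formula on concentric balls increasing to $A$ gives $u=u'$. Consequently, for starting vertices in $B_1$ at distance at most $\epsilon$, the two exit distributions from $A$ differ in total variation by at most $C_r\epsilon^c+o(1)$.

Now couple the walks. Split $B_0$ into finitely many pieces of diameter at most $\epsilon$ with null boundaries. From a common vertex $x\notin B_1$, the rates to vertices outside $B_0$ are equal. The rates into each piece differ by $o(1)(1+|x|)^{-d-\alpha}$. So we can keep the walks together until they enter $B_1$, at points within distance $\epsilon$. We then couple their exit points from $A$, and repeat.

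The discrepancies in the rates cause a failure with probability $o(1)$, by the bound on $G$. By (2) and (3), the number of repetitions has bounded mean. Hence the total failure probability is at most $C_r\epsilon^c+o(1)$. Let $\epsilon\to0$. ∎

*Proof of Theorem 3.* The steps of $\gamma$ are steps of $X$. The number of steps of $X$ in a compact set off the diagonal has mean bounded uniformly in the starting point, by (3). By the Markov property, all its moments are bounded. This gives the moment bounds.

Let $\Phi$ be a bounded Lipschitz function of the given functionals. It suffices to show that $\mathbf E\Phi(\gamma)$ differs by $o(1)$ between $V^0$ and $V^1$ as $\delta_0,\delta_1\to0$. If two paths have the same itinerary in a grid of side $\varepsilon$, their large jumps correspond in order, with endpoints within $\sqrt d\,\varepsilon$. So if two networks give nearly the same law to this itinerary, they give the same value to $\mathbf E\Phi(\gamma)$ up to an error that vanishes with $\varepsilon$.

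Fix $\varepsilon$ and a large $R$. Consider the $d+1$ grids of side $\varepsilon$ shifted by multiples of $\frac{\varepsilon}{d+1}(1,\dots,1)$. Every point is at distance at least $\varepsilon/(2d+2)$ from the cell boundaries of one of them. For small $r$, we can therefore divide the cubes meeting $B(0,R)$ into $d+1$ classes so that, for $Q$ in class $j$, the ball $A_Q$ is at distance at least $\varepsilon/(4d+4)$ from the cell boundaries of grid $j$. Start with all labels $0$, and change them to $1$ one class at a time.

Fix a class, and give its cubes independent labels equal to $1$ with probability $t$. Let $\lambda(t)$ be the resulting probability that the itinerary of $\gamma$ in the corresponding grid lies in a given set. Put $e_Q(\omega)=\mathbf Em_{A_Q}(\gamma)$, computed in the hybrid $\omega$.

Each loop is counted for a bounded number of cubes. So Lemma 8 gives $\sum_Qe_Q(\omega)\le C_{R,\varepsilon}r^c$ for every $\omega$. Write $\omega^{Q,i}$ for $\omega$ with the label of $Q$ set to $i$. Russo's formula and Lemmas 9 and 10 give
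$$|\lambda'(t)|\le\sum_Q\mathbf E_t\big[e_Q(\omega^{Q,1})+e_Q(\omega^{Q,0})\big]+o(1)\le\frac{C_{R,\varepsilon}\,r^c}{t(1-t)}+o(1).$$
There are at most $M=C(R/r)^d$ cubes, so also $|\lambda'|\le M$. Integrating, with the second bound used within $M^{-2}$ of the endpoints,
$$|\lambda(1)-\lambda(0)|\le C_{R,\varepsilon}r^c\log M+2/M+o(1).$$
This tends to $0$ when $\delta_0,\delta_1\to0$ and then $r\to0$.

The final hybrid agrees with $V^1$ on $B(0,R-1)$. The two walks can be coupled up to and including their exit from $B(0,R^{1/2})$, with failure probability $O(R^{-\alpha/2})$. Apply (3) and the stability property, with $R_2=R^{1/4}$ and a fixed $R_1$ covering the supports of the functions $w$. The functionals then agree with probability tending to $1$ as $R\to\infty$. Finally let $\varepsilon\to0$. ∎

## 6. The path near one of its points

From now on $V=\mathbb Z^d$, $\mu=1$ and $J=p$. The weights $W_U$ are invariant under reversal of paths, and $W$ is invariant under translations.

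Let $U$ have finite complement, let $o\in U$, and sample $\gamma$ from $\mathsf L_U^o$, normalized. A *germ* of size $\rho_0\ge1$ at $z$ is a self-avoiding path in $B(z,\rho_0)$. Suppose $\gamma$ runs through the germ and $\rho_0\le R\le|z-o|$. The *$R$-core* is the maximal subpath of $\gamma$ in $B(z,R)$ containing the germ.

If the core is $\eta$, write $\gamma=\xi\oplus\eta\oplus\zeta$. Here $\xi$ ends at a vertex $v^-\notin B(z,R)$ and $\zeta$ starts at a vertex $v^+\notin B(z,R)$. By (4), this configuration has weight $W_U(\eta)\mathsf M_{\eta,R}(\xi,d\zeta)$, where
$$\mathsf M_{\eta,R}(\xi,d\zeta)=p(v^--\eta_{\rm first})\,p(v^+-\eta_{\rm last})\,W_{U\setminus\eta}(\xi)\,\mathsf L^{v^+}_{U\setminus(\eta\cup\xi)}(d\zeta).$$
By (5), the last two factors also equal $\mathsf L^{v^+}_{U\setminus\eta}(d\zeta)\,W_{U\setminus(\eta\cup\zeta)}(\xi)$. Thus, given the core and one arm, the other arm is the loop erasure of a walk as in Lemma 3. For $\xi$, this walk runs backwards and ends at $o$.

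**Lemma 11.** *Let $L\ge8$, $\rho\ge\rho_0$ and $|z-o|\ge KL\rho$. Given the $\rho$-core, the $L\rho$-core lies in $B(z,4\rho)$ with probability at least $c_L$.*

*Proof.* The event is the intersection of an event for $\zeta$ and an event for $\xi$. By Lemma 3(a), each has probability at least $c_L$ given the core and the other arm. ∎

For $U=\mathbb Z^d$ and $o=0$, define a reference measure on pairs of arms with $v^\pm\notin B(z,R)$ by
$$\mathsf M^z_R(\xi,d\zeta)=p(v^--z)\,p(v^+-z)\,W(\xi)\,\mathsf L^{v^+}_{\mathbb Z^d\setminus\xi}(d\zeta).$$
We write $|\cdot|$ for the total variation norm.

**Lemma 12.** *Let $\rho\ge1$, $R=L\rho\le|z|/K$ and $\eta\subset B(z,4\rho)$. Then $|\mathsf M_{\eta,R}-\mathsf M_R^z|\le\varepsilon_L|\mathsf M_R^z|$, where $\varepsilon_L\to0$ as $L\to\infty$.*

*Proof.* We first show that, for $1\le\rho\le R/8$,
$$\mathfrak m\big(\text{loops meeting }B(z,\rho)\text{ and leaving }B(z,R)\big)\lesssim(\rho/R)^{d-\alpha}\tag{7}$$
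when $\rho/R$ is small. Let $H(y,x)$ be the probability that the walk from $y$ first enters $B(z,\rho)$ at $x$. For $|y-z|\ge R$, Lemma 1 with centre $y$ and scale $|y-z|/8$ gives $H(y,x)\lesssim\sum_vH(v,x)(R+|v-z|)^{-d}$. Hence, by (3),
$$q:=\sum_x\sup_{|y-z|\ge R}H(y,x)\lesssim(\rho/R)^{d-\alpha}.$$
Loops making $k$ round trips between the two sets have measure at most $q^k/k$. This proves (7).

Put $B'=B(z,\sqrt L\rho)$. Under the normalized measure $\mathsf M_R^z$, condition on one arm. Lemma 2 shows that the other arm meets $B'$ with probability at most
$$C\,\frac{\|h_{U'}-h_{U'\setminus B'}\|_R}{\|h_{U'\setminus B(z,R)}\|_R}\lesssim L^{-(d-\alpha)/2},$$
where $U'$ is the complement of the first arm.

By (5), the density of $\mathsf M_{\eta,R}$ with respect to $\mathsf M_R^z$ is a product of two factors. The first is a ratio of values of $p$, and tends to $1$ uniformly as $L\to\infty$. The second is at most $1$. By (7), it is at least $\exp(-CL^{-(d-\alpha)/2})$ when both arms avoid $B'$. ∎

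For a germ $\eta$ at $0$, let $g_\eta(z)$ be the probability that $\gamma$ runs through $z+\eta$.

**Lemma 13.** *For every $\varepsilon>0$ there is $M$ such that the following holds for all $\rho_0\ge1$, all germs $\eta,\tilde\eta$ of size $\rho_0$ at $0$, and all $|z|,|z'|\ge M\rho_0$.*

*(a) $g_\eta(z)g_{\tilde\eta}(z')\le(1+\varepsilon)\,g_{\tilde\eta}(z)g_\eta(z')$.*

*(b) The laws of $\gamma$ conditioned to run through $z+\eta$ and through $z+\tilde\eta$ can be coupled so that, with probability at least $1-\varepsilon$, the two paths differ only in subpaths which contain the germs and lie in $B(z,M\rho_0)$.*

*Proof.* Choose $L$ so that $\varepsilon_L$ is much smaller than $\varepsilon$, and put $R_k=L^k\rho_0$. Take independent paths conditioned to run through $z+\eta$ and $z'+\tilde\eta$. Say that trial $k$ succeeds if both $R_{k+1}$-cores lie within distance $4R_k$ of their centres.

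By Lemma 11, trial $k$ has probability at least $c_L^2$ given the two $R_k$-cores, and these determine the earlier trials. Choose $n$ with $(1-c_L^2)^n$ much smaller than $\varepsilon$, and put $M=KL^n$.

Let $\varpi_k$ be the sum of $W(\eta_1)W(\eta_2)$ over the pairs of $R_{k+1}$-cores for which $k$ is the first success. By translation invariance, $\varpi_k$ does not depend on $z$ or $z'$. By Lemma 12, on the event that $k$ is the first success, the unnormalized joint law of the arms is
$$\varpi_k\,\mathsf M^z_{R_{k+1}}\otimes\mathsf M^{z'}_{R_{k+1}}$$
up to a relative error $3\varepsilon_L$ in total variation.

So $g_\eta(z)g_{\tilde\eta}(z')$ equals $\sum_{k<n}\varpi_k|\mathsf M^z_{R_{k+1}}||\mathsf M^{z'}_{R_{k+1}}|$ up to an arbitrarily small relative error. This expression is symmetric in $z,z'$, which proves (a). For $z=z'$, the arms of the two paths have nearly the same law, which proves (b). ∎

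Fix nonzero continuous functions $\varphi:[0,\infty)\to[0,1]$, supported in $(1/2,1)$, and $\psi:\mathbb R^d\to[0,1]$, radial and supported in $\{1<|x|<2\}$. We use two kinds of *counts*, each giving a weight $w_k$ to the index $k$.

- The *vertex count* has $w_k=1$. Its germs are single vertices, and $\rho_0=1$.
- The *jump count* at a large scale $\rho_0$ has $w_k=\varphi(|\gamma_{k+1}-\gamma_k|/\rho_0)$. Its germs are single steps, carrying these weights.

For either count put
$$g_w(z)=\mathbf E\sum_kw_k\mathbf 1_{\{\gamma_k=z\}},\qquad a_w(N)=\sum_z\psi(z/N)g_w(z).$$
For the vertex count we write $g$ and $a$. For the jump count with $\rho_0=rN$ we write $b_N(r)=a_w(N)$. By Theorem 3, $b_N(r)$ converges as $N\to\infty$ to a limit $b(r)$ independent of $p$.

Let $Z_w(R)$ be the weighted sum, over germs starting at $0$, of the total $W$-weight of the self-avoiding paths in $B(0,R)$ that run through the germ.

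**Lemma 14.** *There is $C_0$ such that the following holds, uniformly in the count, for $|z|,R,N\ge C_0\rho_0$.*

*(a) We have*
$$g_w(z)\asymp|z|^{-d}a_w(|z|),\qquad a_w(2N)\asymp a_w(N)\asymp N^{-\alpha}Z_w(N)\asymp a(N)/a(C_0\rho_0).$$

*(b) We have $a(N)\gtrsim N^{d-\alpha}$, and $a_w(R)\lesssim(R/N)^ca_w(N)$ for $R\le N$. Moreover, $b(r)\to\infty$ as $r\to0$.*

*(c) For a stopping time $\sigma$ and a ball $B$ of radius $R$ determined by $\gamma[0,\sigma]$,*
$$\mathbf E\Big[\sum_{k\ge\sigma}w_k\mathbf 1_{\{\gamma_k\in B\}}\,\Big|\,\gamma[0,\sigma]\Big]\lesssim a_w(R).$$

*Proof.* (a) Fix $L$ with $\varepsilon_L\le1/2$. By Lemmas 11 and 12,
$$g_w(z)\asymp Z_w(4\rho)\,|\mathsf M^z_{L\rho}|\qquad\text{for }\rho_0\le\rho\le|z|/(KL).$$
If also $\rho\asymp|z|$, then $|\mathsf M^z_{L\rho}|\asymp|z|^{-d-\alpha}$. For the upper bound, let the arms intersect and use the bound on $G$. For the lower bound, confine $\xi$ to $B(0,c|z|)$, and let the other walk start outside $B(0,3|z|)$ and avoid $B(0,c|z|)$.

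Varying $\rho$ shows that $Z_w$ is doubling. All assertions except the last follow.

Next, $Z_w(C_0\rho_0)\asymp\rho_0^\alpha$. This is clear for vertices. For jumps, the germs have total weight $\asymp\rho_0^{-\alpha}$, and each of the two attached paths contributes $\asymp\rho_0^\alpha$. Here the upper bound uses (3), and the lower bound uses (2) with the two paths confined to disjoint balls. Thus $a_w(C_0\rho_0)\asymp1$. By Lemma 13(a), the ratio $g_w(z)/g(z)$ is constant up to a factor $2$ for $|z|\ge C_0\rho_0$. This gives the last assertion.

(b) By Lemmas 5 and 6, $\gamma$ contains a thick path in $B^*(0,N)$ with probability at least $c$. The walk started from $\nu$ hits a given vertex with probability $\lesssim N^{\alpha-d}$, so a thick path has $\gtrsim N^{d-\alpha}$ vertices. With (a), this gives $a(N)\gtrsim N^{d-\alpha}$.

By (a), $b_N(r)\asymp a(N)/a(rN)$ for small $r$ and large $N$. If $b(r)$ stayed bounded along a sequence $r\to0$, iteration would give $a(N)=N^{o(1)}$, a contradiction. Hence $b(r)\to\infty$. In particular, $a(N)\ge2a(r_0N)$ for some $r_0<1$ and all large $N$. Iterating this and using (a) proves the remaining bound.

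(c) We may move $\sigma$ to the next visit to $B$. Put $o=\gamma_\sigma$, $U=\mathbb Z^d\setminus\gamma[0,\sigma-1]$ and $h=h_U$, the probability of staying in $U$. By (4), the future of $\gamma$ has law $\mathsf L_U^o/h(o)$. Let $G_U$ be the Green function of $U$, and centre all norms at $o$.

The last-exit decomposition at $B(o,R')$ and Lemma 2 give
$$\|h\|_{R'}\sum_{v\in B(o,R')}G_U(o,v)\lesssim h(o),\qquad R'\ge1.\tag{8}$$
Lemma 1 gives $\|h\|_\rho\lesssim(R'/\rho)^\alpha\|h\|_{R'}$ for $R'\ge\rho$. Summing over $R'=2^j\rho$, we obtain
$$\|G_U(o,\cdot)\|_\rho\,\|h\|_\rho\lesssim\rho^{-d-\alpha}h(o).$$

For $|z-o|\ge C_0\rho_0$, apply Lemma 11 with $L=8$ and $\rho=|z-o|/(8K)$. Since $W_U\le W$, the conditional mean count at $z$ is
$$\lesssim Z_w(4\rho)\,\|G_U(o,\cdot)\|_\rho\,\|h\|_\rho/h(o)\lesssim g_w(z-o).$$

The conditional mean count in $B(o,C_0\rho_0)$ is bounded. This is trivial for vertices. For jumps, it is at most the mean number of such jumps of the conditioned walk, which is bounded by (8). Now sum over $z\in B(o,2R)$, using (a) and (b). ∎

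## 7. Convergence in the natural parametrization

We work with the normalization $a(N)$, and pass to $\mathsf n(N)$ at the end. Put $\Gamma^N_t=N^{-1}\gamma_{\lfloor a(N)t\rfloor}$.

**Lemma 15.** *The processes $\Gamma^N$ are tight in the $J_1$ topology as $N\to\infty$.*

*Proof.* Let $\rho$ be large. On paths in $B^*=B^*(z,\rho)$ we have $\mathsf P=W_{B^*}$, with total mass $\lesssim\rho^{d+\alpha}$. Write $|\xi|$ for the number of vertices of $\xi$.

Count the paths through a vertex $y$ of the inner half of $B^*$ that stay within a small multiple of $\rho$ from $y$. By (7) and Lemma 14(a),
$$\sum_\xi|\xi|\,\mathsf P(\xi)\gtrsim\rho^{d+\alpha}a(\rho).$$
By (3) and (4), the loop-erased walk from the first vertex of $\xi$ follows $\xi$ and then leaves $B^*$ for good with probability $\gtrsim\rho^{-\alpha}W(\xi)$. For a given first vertex these events are disjoint. So Lemma 14(c) gives
$$\sum_\xi|\xi|^2\,\mathsf P(\xi)\lesssim\rho^{d+\alpha}a(\rho)^2.$$
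By the Paley–Zygmund inequality, the paths with at least $c\,a(\rho)$ vertices have $\mathsf P$-measure at least $c\rho^{d+\alpha}$. We use these families in Lemma 5.

First take $\sigma=0$ and the scales between $\sqrt R\,N$ and $RN$, all of which are free. With probability tending to $1$ as $R\to\infty$, the path makes at least $c\,a(\sqrt R\,N)\gtrsim R^ca(N)$ steps before leaving $B(0,RN)$. This gives compact containment.

Next take any stopping time $\sigma$, and $n$ scales with $\rho_{n+1}=\varepsilon N$. Apply Lemmas 4 and 5 on the event $|\gamma_\sigma|<RN$. Except with probability $C_{R,\varepsilon}e^{-cn}$, the path makes at least $c_{n,\varepsilon}a(N)$ further steps before leaving $B(\gamma_\sigma,\varepsilon N)$. Aldous's criterion [A] now applies. ∎

We next compare the number of steps with the number of jumps. For small $\theta$, let $\chi_\theta$ be a continuous radial function with values in $[0,1]$. Let it equal $1$ for $2\theta\le|x|\le1/\theta$ and vanish unless $\theta\le|x|\le2/\theta$. Put
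$$u_k=\frac{\chi_\theta(\gamma_k/N)}{a(N)},\qquad u_k'=\frac{\chi_\theta(\gamma_k/N)}{b_N(r)}\,\varphi\Big(\frac{|\gamma_{k+1}-\gamma_k|}{rN}\Big),\qquad\Delta_k=\sum_{j\le k}(u_j-u_j').$$

**Lemma 16.** *For all $\theta,\varepsilon>0$,*
$$\lim_{r\to0}\limsup_{N\to\infty}\mathbf P\big(\sup_k|\Delta_k|\ge2\varepsilon\big)=0.$$

*Proof.* By Lemma 14(b) we may assume $u_k,u_k'\le\varepsilon/2$. Put
$$\Delta_k^*=\max_{j\le k}|\Delta_j|,\qquad\Theta_k=\min\big(1,(2-\Delta_k^*/\varepsilon)_+\big),\qquad\Phi_k=\Delta_k\Theta_k.$$
Then $|\Phi_k|\le2\varepsilon$, the sequence $\Theta_k$ is nonincreasing, and $\Theta_0=1$. Moreover, $\Theta_k>\Theta_{k+1}$ forces $|\Delta_k|\ge\varepsilon/2$. Using $\Delta_k(\Delta_k-\Delta_{k-1})\ge\frac12(\Delta_k^2-\Delta_{k-1}^2)$ and summing by parts, we get
$$\sum_k\Phi_k(u_k-u_k')\ge\frac12\sum_k(\Theta_k-\Theta_{k+1})\Delta_k^2\ge\frac{\varepsilon^2}8\,\mathbf 1\{\sup_k|\Delta_k|\ge2\varepsilon\}.\tag{9}$$
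It remains to show that the left side has small mean.

Fix $\varepsilon'>0$, take $M\ge C_0$ from Lemma 13, and let $Mr\le\theta$. Use $\rho_0=rN$ in that lemma, and let $w$ be the jump count at this scale. Part (a) gives
$$\frac{g_w(z)}{b_N(r)}=(1+O(\varepsilon'))\,\frac{g(z)}{a(N)},\qquad|z|\ge\theta N.\tag{10}$$

Split $\mathbf E\sum_k\Phi_ku_k$ and $\mathbf E\sum_k\Phi_ku_k'$ according to $z=\gamma_k$ and the germ. By (10), the total weights of $z$ in the two sums agree up to a factor $1+O(\varepsilon')$. These weights have sum at most $C_\theta$.

Couple the conditioned paths by Lemma 13(b). When the coupling succeeds, each of $\Delta_k$ and $\Delta_k^*$, taken at the visit to $z$, differs between the two paths by at most a quantity $\Xi$. Here $\Xi$ is $2/b_N(r)$ plus the sum of $u_j+u_j'$ over the vertices of both paths in $B(z,MrN)$. The two values of $\Phi_k$ then differ by at most $3\Xi$.

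Conditioning on the earlier of two indices, Lemma 14(b) and (c) give
$$\mathbf E\sum_{j,k}(u_k+u_k')(u_j+u_j')\,\mathbf 1\{|\gamma_j-\gamma_k|<MrN\}\le C_\theta(Mr)^c .$$
Hence the left side of (9) has mean at most $C_{\theta,\varepsilon}\big(\varepsilon'+(Mr)^c+1/b_N(r)\big)$. Let $N\to\infty$, then $r\to0$, then $\varepsilon'\to0$. ∎

*Proof of Theorem 1.* **Convergence.** Let $f\in C_c(\mathbb R\times\mathbb R^d)$ vanish for $t\ge T_0$. Put
$$I_f^N=\int_0^\infty f(t,\Gamma^N_t)\,dt,\qquad\Psi_f^N=\sum_kf(t_k,\gamma_k/N)\,u_k',\qquad t_k=\sum_{j<k}u_j'.$$

For small $\theta$, with high probability $\Gamma^N$ stays in $B(0,1/\theta)$ up to time $T_0+1$. By Lemma 14, the mean time it spends in $B(0,2\theta)$ is $O(\theta^c)$. So Lemma 16 shows that
$$\max_{k\le(T_0+1)a(N)}\big|t_k-k/a(N)\big|\to0$$
in probability when $N\to\infty$, then $r\to0$, then $\theta\to0$.

By tightness, with high probability $[0,T_0+1]$ splits into a bounded number of intervals on each of which $f(t,\Gamma_t^N)$ has small oscillation. Summing over these intervals shows that $I_f^N-\Psi_f^N\to0$ in probability, in the same order of limits.

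Since $b_N(r)\to b(r)>0$, Theorem 3 applies to finitely many $\Psi_f^N$ with $r,\theta$ fixed. Therefore all subsequential limits of $\Gamma^N$ give the same joint law to the integrals $\int f(t,\Gamma_t)\,dt$. These integrals determine the law of a càdlàg process. By Lemma 15, $\Gamma^N$ converges to a process $\Gamma$.

By Theorem 3, the limit is unchanged if we change $p$ or rotate the lattice. As $\psi$ is radial, $\Gamma$ is invariant under orthogonal maps.

**Scaling.** The exit time $T$ of $\Gamma$ from the unit ball is positive by right continuity. It is finite by Lemma 14(c) and Fatou's lemma.

Fix $\lambda>0$. By Lemma 14(a), the ratio $q_N=a(\lambda N)/a(N)$ is bounded away from $0$ and $\infty$. Also $\Gamma_t^{\lambda N}=\lambda^{-1}\Gamma^N_{q_Nt}$. So for each limit point $q$ of $q_N$, the processes $(\Gamma_{qt})$ and $(\lambda\Gamma_t)$ have the same law. Two different limit points would make the law of $T$ invariant under a nontrivial dilation, which is impossible.

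Thus $q_N$ converges for every $\lambda$. Hence $a$ is regularly varying with some index $\beta$, and $\Gamma$ has the stated scaling. The index is determined by the law of $\Gamma$, and Lemma 14(b) gives $\beta\ge d-\alpha$.

**The bound $\beta<\alpha$.** Let $S'$ be an independent copy of $S$. By (4), $g(z)$ is the sum over paths $\xi$ from $0$ to $z$ of $W(\xi)$ times the probability that a walk from $z$ never returns to $\xi$. Reversing and translating $\xi$ gives
$$\mathsf n(N)=\sum_{m\ge0}\mathbf P\big(|S_m|<N,\ S'[1,\infty)\cap\mathrm{LE}(S[0,m])=\emptyset\big).$$

Let $m\ge N^{\alpha/2}$. Apply (3) and the stability property with $\tau=\tau_{B(0,N^{1/4})}$, $R_2=N^{1/8}$ and $R_1=N^{1/16}$. With probability $1-O(N^{-c})$, the path $\mathrm{LE}(S[0,m])$ contains $\gamma\cap B(0,N^{1/16})$.

Now apply Lemma 7 with mesh $\delta=N^{-1/16}$, $r=\sqrt\delta$ and $E=\{0\}$. It shows that $S'[1,\infty)$ hits $\gamma\cap B(0,N^{1/16})$ with probability $1-O(N^{-c})$. So the $m$-th term is $O(N^{-c})$.

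It is also $O(N^dm^{-d/\alpha})$, by the local limit theorem. Splitting the sum at $m=N^{\alpha+\epsilon}$ gives
$$\mathsf n(N)\lesssim N^{\alpha/2}+N^{\alpha+\epsilon-c}+N^{\alpha-\epsilon(d-\alpha)/\alpha}.$$
Since $a(N)\le\mathsf n(2N)$, a small $\epsilon$ gives $\beta<\alpha$.

The next proof shows that $\mathsf n(N)/a(N)$ tends to a constant depending only on $d,\alpha$ and $\psi$. Replacing $a$ by $\mathsf n$ therefore only rescales time by that constant. ∎

*Proof of Theorem 2.* By (10) and Theorem 3, the measures giving mass $g(z)/a(N)$ to $z/N$ converge vaguely on $\mathbb R^d\setminus\{0\}$. The limit is invariant under orthogonal maps. It is homogeneous of degree $\beta$ because $a$ is regularly varying. So it equals $c_\psi|x|^{\beta-d}dx$, where $c_\psi^{-1}=\int\psi(x)|x|^{\beta-d}dx$.

Apply Lemma 13(a) to the one-vertex germs $0$ and $e$, with $|e|<\rho_0$. It shows that $g(z+e)/g(z)$ is independent of $z$, up to a factor $1+\varepsilon$, for $|z|\ge M\rho_0$. Along a progression $z_0,z_0+e,\dots,z_0+je$ with $|z_0|$ very large, the product of these ratios is $\asymp1$ by Lemma 14(a). Letting $j\to\infty$ shows that each ratio lies between $(1+\varepsilon)^{-1}$ and $1+\varepsilon$.

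Thus $g(z+e)/g(z)\to1$ as $|z|\to\infty$ and $|e|/|z|\to0$. Together with the vague convergence, this gives $g(z)\sim c_\psi\,a(|z|)|z|^{-d}$. Summing over $|z|<N$, we obtain $\mathsf n(N)\sim c_\psi\sigma_d\,a(N)/\beta$, and the theorem follows. ∎

*Proof of Corollary 1.* We have already seen that $0<T<\infty$. For all but countably many $R$, the exit time from $B(0,R)$ is almost surely $J_1$-continuous at $\Gamma$. By scaling this holds for $R=1$, so $M_N/\mathsf n(N)\to T$ in law. Finally, $M_N\le\#(\gamma\cap B(0,N))$, and the second moment of this number is $O(\mathsf n(N)^2)$ by Lemma 14(c). Hence the means converge. ∎
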